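\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\cl}[1]{\langle #1\rangle}
\DeclareMathOperator{\Holant}{Holant}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}

\title{Holant Problems for Regular Graphs on Arbitrary Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We list the tractable spin systems on $k$-regular graphs, for every $k\ge3$, every number of spins and every symmetric complex edge function. They are those whose partition functions come from quadratic Gauss sums over finite abelian groups. All others are \#P-hard, even on simple bipartite graphs of large girth. For nonnegative weights the Bulatov--Grohe criterion holds in every degree $k\ge3$, which proves the conjecture of Dyer and Greenhill that degree three suffices for the hardness of counting graph homomorphisms. The classification extends to Holant problems on biregular bipartite graphs with an arbitrary symmetric signature on each side.
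\end{abstract}

\section{Introduction}

This paper concerns spin systems on regular graphs. Fix an integer $k\ge3$ and a symmetric complex $q\times q$ matrix $A$, called the edge function. The input is a $k$-regular graph $G$, possibly with loops and parallel edges, and the output is
\[
Z_A(G)=\sum_{\sigma:V(G)\to[q]}\ \prod_{uv\in E(G)}A(\sigma(u),\sigma(v)).
\]
If $A$ is the adjacency matrix of a graph $H$, this is the number of homomorphisms from $G$ to $H$. Every symmetric tensor is a sum of $k$th powers, so these are also exactly the Holant problems defined by one symmetric signature of arity $k$ on a finite domain. Throughout, the constants defining a problem are algebraic, and \emph{hard} means \#P-hard under polynomial-time Turing reductions.

Without a degree restriction, $Z_A$ was classified for $0$-$1$ matrices by Dyer and Greenhill \cite{DG}, for nonnegative matrices by Bulatov and Grohe \cite{BG}, for real matrices by Goldberg, Grohe, Jerrum and Thurley \cite{GGJT}, and for complex matrices by Cai, Chen and Lu \cite{CCL}. The hard cases stay hard under some degree bound that depends on $A$ \cite{DG,GCD,CG}. Dyer and Greenhill conjectured that for $0$-$1$ matrices the bound can always be taken to be $3$.

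For a prescribed degree, Kowalczyk and Cai \cite{KC} listed the tractable cases when $q=2$ and $k=3$, and later when $q=2$ and $k$ is arbitrary \cite{CK}. Explicit lists are also known for symmetric Boolean signatures \cite{CGW1} and for a symmetric Boolean signature opposite {\sc Equality} on cubic bipartite graphs \cite{CFL,YL}. On larger domains there are lists under extra assumptions, such as invariance under all permutations of the domain \cite{CGW2}, or real values together with free unary signatures \cite{LM2}.

After the full Boolean dichotomy of Liu, Meng and Wang \cite{LMW}, Zhou \cite{Zhou} proved a decidable dichotomy for Holant problems on every finite domain (see also \cite{RE}). It is therefore already known that each of our problems is in FP or hard. Zhou's criterion is a test to be run on the four-legged gadgets of a given problem. Our contribution is to determine which edge functions are tractable, in closed form and for all $q$ and $k$.

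A function $Q:L\to\C^\times$ on a finite abelian group is \emph{quadratic} if $Q(x+y)/(Q(x)Q(y))$ is a character in each variable. A \emph{$(k,\ell)$-Gauss block} is a matrix
\[
B(x,y)=\lambda\,\theta(x)\,\eta(y)\,\chi(x,y)\qquad(x\in L,\ y\in R),
\]
where $\chi:L\times R\to\C^\times$ is a perfect pairing of finite abelian groups, $\lambda\ne0$ is algebraic, and $\theta^k$ and $\eta^\ell$ are quadratic. A \emph{$k$-Gauss matrix} is, up to relabeling its index set, a direct sum of matrices of two kinds:
\begin{itemize}
\item $(k,k)$-Gauss blocks with $L=R$, $\theta=\eta$ and $\chi$ symmetric;
\item matrices $\left[\begin{smallmatrix}0&B\\B^{\mathrm T}&0\end{smallmatrix}\right]$, where $B$ is a $(k,k)$-Gauss block.
\end{itemize}
The groups may be trivial and the sum may be empty. We can now state the main result.

\begin{theorem}\label{thm:main}
Let $k\ge3$ and let $A$ be a symmetric complex matrix of any order. Computing $Z_A$ on $k$-regular graphs is in {\rm FP} in the following two cases.
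\begin{enumerate}
\item $A$ is a $k$-Gauss matrix.
\item $A$ is singular, and $Z_A=Z_C$ on all $k$-regular graphs for some $k$-Gauss matrix $C$ of order at most $\rank A$.
\end{enumerate}
In every other case it is {\rm\#P}-hard, even on simple bipartite $k$-regular graphs of girth at least any fixed $\gamma$.
\end{theorem}

For $A=\left[\begin{smallmatrix}a&1\\1&b\end{smallmatrix}\right]$ the tractable cases are $ab=1$, $a=b=0$, and $ab=-1$ with $a^{4k}=1$. For $k=3$ this is the list of \cite{KC}. Case 2 is needed because of cancellation. For example, when $k$ is odd, the partition function of $A'\otimes\left[\begin{smallmatrix}1&-1\\-1&1\end{smallmatrix}\right]$ vanishes on nonempty $k$-regular graphs, whatever $A'$ is. For nonnegative weights the degree restriction creates no new tractable cases.

\begin{theorem}\label{thm:nonneg}
Let $k\ge3$ and let $A$ be symmetric and nonnegative. If every connected component of $A$ has rank at most $1$ or is bipartite of rank $2$, then $Z_A$ is in {\rm FP}. Otherwise $Z_A$ is {\rm\#P}-hard on simple bipartite $k$-regular graphs of girth at least any fixed $\gamma$.
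\end{theorem}

The case $k=3$ contains the Dyer--Greenhill conjecture. We also classify the bipartite model with two arbitrary symmetric signatures.

\begin{theorem}\label{thm:pair}
Let $f$ and $g$ be symmetric complex functions of arities $k,\ell\ge3$ on $[q]$. Consider the Holant problem on $(k,\ell)$-biregular bipartite graphs with $f$ on the left and $g$ on the right. Suppose there is a direct sum $B$ of $(k,\ell)$-Gauss blocks, of order at most $q$, such that every instance has value $\sum_\sigma\prod_{uv}B(\sigma(u),\sigma(v))$, where $u$ is the left end of $uv$. Then the problem is in {\rm FP}. Otherwise it is {\rm\#P}-hard, even on simple graphs of girth at least any fixed $\gamma$.
\end{theorem}

The theorem of \cite{KC} also classifies planar inputs, and we do not extend that part. For planar inputs of unrestricted degree with nonnegative weights, see \cite{CT,LM1}.

The hardness proofs in \cite{KC} examine the eigenvalues of particular gadgets. For unbounded $q$ we work instead with the Zariski closure of the set of all gadgets, in three steps.
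(1) We pass to signatures of minimal norm, and show that their complex conjugates lie in this closure.
(2) We show that a positive definite operator on two wires in the closure gives hardness unless it is a tensor product.
(3) Using Perron--Frobenius theory for completely positive maps, we deduce that a symmetric signature of arity at least three either gives hardness or is a weighted {\sc Equality} in an orthonormal basis. In the latter case an actual gadget supplies the dual {\sc Equality}. This gives vertices of unbounded degree, from which the Gauss blocks can be read off.

Steps (1) and (2) have close counterparts in \cite{Zhou}, and we claim no novelty for these tools. That paper uses minimal norms on covers of a fixed graph, tensor powers, and interpolation by words, and its Theorem 3.1 is a version of step (2) for conjugate-closed sets. We prove the forms that we need, so our results do not depend on \cite{Zhou}. Closed orbits were used earlier for gadget spans by Draisma and Regts \cite{DR} and for Holant problems by Cai and Young \cite{CY}. Step (3) and the three theorems above are the new part.

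Section~\ref{sec:background} fixes notation and normalizes the signatures. Section~\ref{sec:interpolation} carries out steps (1) and (2). Section~\ref{sec:complex} carries out step (3) and proves Theorems~\ref{thm:main} and~\ref{thm:pair}. Section~\ref{sec:nonneg} proves Theorem~\ref{thm:nonneg}.

\section{Notations and Background}\label{sec:background}

Besides standard facts about algebraic groups and their invariants, we use the following results.
\begin{description}
\item[(BG)] For a symmetric nonnegative matrix $N$, computing $Z_N$ on all graphs is in FP if every connected component of $N$ has rank at most $1$ or is bipartite of rank $2$. Otherwise it is hard \cite{BG}.
\item[(IS)] Counting independent sets, or equivalently vertex covers, in loopless $3$-regular graphs is hard \cite{XZZ}.
\item[(GS)] For fixed $N$, the sum $\sum_{x\in\mathbb Z_N^n}e^{2\pi i p(x)/N}$ is computable in polynomial time from an integer polynomial $p$ of degree at most two \cite{CCLL}.
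\item[(KN)] Let a product of general linear groups act rationally on a Hermitian space, with the unitary groups acting isometrically. If $T\mapsto\|Tw\|^2$ has a critical point at the identity, then the orbit of $w$ is closed \cite{KN}.
\item[(PF)] Let $\Theta(Y)=\sum_iN_iYN_i^\dagger$ be a nonzero map on square matrices. The $N_i$ are called its \emph{Kraus operators}. If they have no common invariant subspace other than zero and the whole space, then the spectral radius of $\Theta$ is a simple eigenvalue with a positive definite eigenvector \cite{EH}.
\end{description}
We also use that a nonempty semialgebraic set defined over the real algebraic numbers has an algebraic point.

\subsection{$\F$-gates and their closure}

Let $V=\C^r$ with its standard Hermitian inner product. A \emph{signature} with $a$ outputs and $b$ inputs is a tensor in $V^{\otimes a}\otimes(V^*)^{\otimes b}$. Its outputs and inputs are its \emph{legs}. An operator on $V^{\otimes m}$ is said to act on $m$ \emph{wires}. The \emph{adjoint} $h^\dagger$ is obtained by conjugating the entries of $h$ and exchanging inputs with outputs. We write $M^{(i)}h$ for the result of applying a matrix $M$ to output $i$ of $h$.

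Let $\F$ be a set of signatures with entries in one number field. A \emph{signature grid} over $\F$ has a member of $\F$ at each vertex, and each edge joins an output to an input. Its value is the full contraction, and $\Holant(\F)$ is the problem of computing this value. If $\F$ is infinite, a reduction to $\Holant(\F)$ must use a fixed finite subset of $\F$.

An \emph{$\F$-gate} is a grid with dangling edges, and its signature is the tensor obtained by contracting the other edges. A gate may be disconnected and may contain bare wires. For each pattern of legs, take the Zariski closure of the set of scalar multiples of gate signatures. Let $\cl\F$ be the union of these closed sets. Contraction is polynomial, so a gate built from members of $\cl\F$ has its signature in $\cl\F$. Membership in $\cl\F$ does not by itself allow a signature to be used in a reduction.

We call $\F$ \emph{self-adjoint} if $h^\dagger\in\cl\F$ for all $h\in\F$. Then $\cl\F$ is closed under adjoints, because taking adjoints is a homeomorphism in the Zariski topology. Put
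\[
K_m=\cl\F\cap\GL(V^{\otimes m}).
\]
This is a closed submonoid of $\GL(V^{\otimes m})$, and hence an algebraic group. If $P\in K_m$ is positive definite, then
\begin{equation}\label{eq:powers}
P^z\in K_m\quad\text{for all }z\in\C .
\end{equation}
Indeed, a polynomial evaluated at $P^z$ has the form $\sum_ic_i\alpha_i^z$ with distinct $\alpha_i>0$. If it vanishes for all positive integers $z$, then every $c_i$ is zero.

\subsection{Balanced pairs}

Let $f$ be a signature with $k$ outputs and no inputs. Its \emph{slices} are the matrices $f_a(x,y)=f(x,y,a)$ for $a\in[r]^{k-2}$. When $f$ is symmetric, put
\[
\rho_f=\sum_af_a\bar f_a=\sum_af_af_a^\dagger .
\]
The range of $\rho_f$ is the smallest subspace $U$ with $f\in U^{\otimes k}$. For a symmetric $g$ with $\ell$ inputs and no outputs, put $\rho_g=\rho_{g^\dagger}$. The problem $\Holant(f,g)$ is the one in Theorem~\ref{thm:pair}. We call $(f,g)$ \emph{balanced} if $\rho_f=\rho_g$ and this matrix is invertible. We allow $r=0$, in which case every nonempty grid has value zero.

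\begin{lemma}\label{lem:balance}
\begin{enumerate}
\item Every pair of symmetric signatures on $\C^q$ as above has the same grid values as a balanced pair on some $\C^r$ with $r\le q$.
\item For every symmetric matrix $A$ there is a symmetric $f$ of arity $k$ on some $\C^r$, $r\le\rank A$, with $\rho_f$ real and invertible, such that contracting copies of $f$ along any $k$-regular graph $G$ by the form $u^{\mathrm T}v$ gives $Z_A(G)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $T\in\GL_q$ act by $T$ on outputs and by $T^{-1}$ on inputs. This holographic transformation preserves grid values, so they are constant on the closure of the orbit. Choose an algebraic point of that closure minimizing $\|f\|^2/k+\|g\|^2/\ell$. For Hermitian $H$, the derivative along $e^{tH}$ is $2\tr H(\rho_f-\rho_g)$. Hence $\rho_f=\rho_g$. Restrict both signatures to the range of this matrix.

(2) Write $A(x,y)=b_x^{\mathrm T}b_y$ with $b_x\in\C^{\rank A}$, and put $f_A=\sum_xb_x^{\otimes k}$. Its contraction along $G$ is $Z_A(G)$. The same holds throughout the closure of its orbit under the complex orthogonal group. Let $f$ be an algebraic point of minimal norm in that closure. For real antisymmetric $S$, the matrix $e^{itS}$ is orthogonal and $iS$ is Hermitian. Differentiation gives $\tr(S\rho_f)=0$, so $\rho_f$ is symmetric and therefore real. Restrict $f$ to the range of $\rho_f$, using a real orthonormal basis.
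\end{proof}

In part 2, let $g$ be the array $f$ with its legs read as inputs. Then $\rho_g=\bar\rho_f=\rho_f$, so $(f,g)$ is balanced. The problem $\Holant(f,g)$ is $Z_A$ on bipartite $k$-regular graphs.

\section{Interpolation Techniques}\label{sec:interpolation}

\subsection{Invertible gates}

The invertible part of the closure can be used in reductions. This develops the idea of anti-gadgets \cite{CKW}; compare \cite[Lemma 2.4 and Theorem 2.6]{Zhou}.

\begin{lemma}\label{lem:words}
Fix $m$ and $c$. Consider grids whose vertices carry signatures from a fixed finite subset of $\F$, or variable operators $X_1,\dots,X_c$ on $m$ wires. With an oracle for $\Holant(\F)$, one can compute in polynomial time a polynomial in $X_1,\dots,X_c$ that agrees with the value of the grid on $K_m^c$. In particular, adding finitely many algebraic elements of $K_m$ to $\F$ does not increase the complexity.
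\end{lemma}

\begin{proof}
The monoid $\mathcal M$ generated by $2I$ and the invertible gate signatures is dense in $K_m$. Its entries lie in a number field $\mathbb K$. Choose a finitely generated submonoid whose closure $J$ has maximal dimension. Adding any $M\in\mathcal M$ to the generators leaves the identity component $J^0$ unchanged. Thus $M$ normalizes $J^0$ and has a power in $J^0$. So $K_m/J^0$ is a linear algebraic group over $\mathbb K$ with a dense set of $\mathbb K$-points of finite order. Matrices of a given size and of finite order over $\mathbb K$ have bounded order. Hence the quotient has finite exponent, and is finite. After adding one generator from each coset, we have finitely many elements of $\mathcal M$ whose products are dense in $K_m$.

Suppose the grid has $n$ vertices. Let $\nu(X)$ be the vector of all monomials of degree at most $n$ in the entries of $X=(X_1,\dots,X_c)$. It has polynomial length. Multiplying one $X_i$ by a generator acts linearly on $\nu(X)$. Starting from $\nu(I,\dots,I)$, apply these linear maps repeatedly, keeping a vector only when it enlarges the span. This produces polynomially many tuples of words, of polynomial length and bit size. By density their vectors span the same space as $\nu(K_m^c)$.

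The oracle gives the value of the grid at each of these tuples, since the factors $2I$ only contribute known scalars. Solve for a polynomial of degree at most $n$ taking these values. It agrees with the value of the grid on $K_m^c$.
\end{proof}

An arbitrary matrix can be used once.

\begin{lemma}\label{lem:once}
Let $\F$ be self-adjoint and let $P$ be a fixed algebraic operator on $V$. Evaluating grids over $\F$ with $P$ inserted on a single edge reduces to $\Holant(\F)$.
\end{lemma}

\begin{proof}
The value is $\tr(PM)$, where $M$ is the signature of a gate on one wire. The linear span of such signatures is closed under adjoints. Let $P'$ be the orthogonal projection of $P$ onto this span for the inner product $\tr(X^\dagger Y)$. Then $\tr(PM)=\tr(P'M)$, and $P'$ is a fixed linear combination of gate signatures with algebraic coefficients.
\end{proof}

\subsection{Adjoint signatures}

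A \emph{cover} of a graph $G_0$ is a finite graph with a map to $G_0$ that is bijective on the edges at each vertex. It need not be connected.

\begin{lemma}\label{lem:adjoint}
Let $(f,g)$ be balanced and let $G_0$ be a connected simple $(k,\ell)$-biregular bipartite graph. Consider the gates obtained from covers of $G_0$ by deleting one vertex labeled $f$. Then $f^\dagger$ lies in the Zariski closure of the scalar multiples of their signatures. The corresponding statement holds for $g$. In particular, $\{f,g\}$ is self-adjoint.
\end{lemma}

\begin{proof}
Fix $n\ge1$ and regard $f^{\otimes n}$ and $g^{\otimes n}$ as signatures of arities $k$ and $\ell$ on $V^{\otimes n}$. They form a balanced pair, with matrix $\rho_f^{\otimes n}$. Place them on the vertices of $G_0$ to obtain a tuple $w=(w_v)$. Let $\mathbb G$ be a product of copies of $\GL(V^{\otimes n})$, one for each edge of $G_0$, each acting on the two legs of its edge. Balance says that $\sum_v\|w_v\|^2$ is critical under this action. By (KN), the orbit of $w$ is closed.

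Suppose $T\in\mathbb G$ fixes $w$, and write $T=T_0e^H$ with $T_0$ unitary and $H$ Hermitian. The function $\|e^{tH}w\|^2$ is a sum of real exponentials with nonnegative coefficients. Its derivative at $0$ vanishes, and its values at $0$ and $1$ agree. By convexity $Hw=0$. So $(T^\dagger)^{-1}=T_0e^{-H}$ also fixes $w$. Taking adjoints shows that $T$ fixes each $w_v^\dagger$.

Let $v$ be a vertex labeled $f$. The rule $Tw\mapsto Tw_v^\dagger$ is now a well-defined regular map on a closed orbit. Extend it to a polynomial map on the space of tuples, and average over the unitary subgroup of $\mathbb G$. The result is a $\mathbb G$-equivariant polynomial map sending $w$ to $w_v^\dagger$.

By the first fundamental theorem for general linear groups, this map is a linear combination of gates in which every edge joins legs belonging to the same edge of $G_0$. Each such gate becomes a cover of $G_0$ when a copy of $v$ is attached to its dangling edges. If its signature over $(f,g)$ is $h$, then its signature over $w$ is $h^{\otimes n}$. Hence
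\[
(f^\dagger)^{\otimes n}=\sum_jc_jh_j^{\otimes n}
\]
for signatures $h_j$ of the stated kind. A homogeneous polynomial of degree $n$ that vanishes on all such signatures therefore vanishes at $f^\dagger$. This holds for every $n$, which proves the claim. The proof for $g$ is the same.
\end{proof}

\begin{corollary}\label{cor:girth}
For a balanced pair and any fixed $\gamma\ge3$, the problem $\Holant(f,g)$ reduces to its restriction to simple graphs of girth at least $\gamma$.
\end{corollary}

\begin{proof}
Choose $G_0$ of girth at least $\gamma$. A suitable cover of the complete bipartite graph will do, since free groups are residually finite. Contracting $f$ with $f^\dagger$ along $k-1$ legs gives the invertible matrix $\rho_f$. Invertibility is a Zariski open condition. So, by Lemma~\ref{lem:adjoint}, some cover of $G_0$ with one edge cut has an invertible signature $M$.

Given a grid with $n$ edges, insert a chain of $j$ copies of this gate in every edge, and call the value $z_j$. A cycle in the new graph either stays in one copy or traverses a whole chain. For $j\ge\gamma$ the graph is therefore simple and has girth at least $\gamma$. The sequence $z_j$ satisfies the linear recurrence given by the characteristic polynomial of $\operatorname{Sym}^nM$. This recurrence has polynomial order and nonzero constant term. Running it backwards gives $z_0$.
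\end{proof}

\subsection{Two-wire construction}

In this subsection we assume that $\F$ is self-adjoint and that $K_2$ contains a positive definite $P$ which is not a tensor product of two operators on $V$.

Let $\tau$ be the trace normalized by $\tau(I)=1$, and let $\tau_i$ be the normalized partial trace over wire $i$. Let $W$ be the real space of traceless Hermitian operators on $V$, with inner product $\tau(EF)$. An element of $W^{\otimes n}$ is an operator on $n$ wires. It is also a tensor with $n$ \emph{$W$-legs}, and these can be contracted by the inner product. Put
\[
\LL_n=\operatorname{Lie}(K_n)\cap W^{\otimes n}.
\]
This real vector space has an algebraic basis and is invariant under permutations of the legs. Since $K_n$ is closed under adjoints, the complex span of $\LL_n$ is $\operatorname{Lie}(K_n)\cap W_\C^{\otimes n}$.

If $X(t_1,\dots,t_s)$ is an analytic family in $\cl\F$ with $X(0)=I$, then $\log X$ lies in $\operatorname{Lie}(K_n)$ near $0$. So do all its Taylor coefficients.

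\begin{lemma}\label{lem:lie}
A connected network of tensors from the spaces $\LL_m$, with $n\ge1$ free $W$-legs, evaluates to an element of $\LL_n$. Moreover, $\LL_n\ne0$ for infinitely many $n$.
\end{lemma}

\begin{proof}
Let $H\in\LL_a$ and $H'\in\LL_b$ share exactly one wire, numbered $0$. The family $\tau_0(e^{sH}e^{tH'})$ has no linear terms. The coefficient of $st$ in its logarithm is thus $\tau_0(HH')$, which is the contraction of $H$ and $H'$ along one $W$-leg. To contract two legs of the same $H$, close the corresponding two wires of $e^{tH}$ into a single loop and divide by $r$. This operation sends $E\otimes F$ to $\tau(EF)$, so the coefficient of $t$ is the required contraction. These two operations build every connected network.

By \eqref{eq:powers}, $H_0=\log P$ lies in $\operatorname{Lie}(K_2)$. Taking partial traces of $e^{tH_0}$ shows that $\tau_1H_0$ and $\tau_2H_0$ lie in $\operatorname{Lie}(K_1)$. Hence
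\[
H=H_0-(\tau_2H_0)\otimes I-I\otimes(\tau_1H_0)+\tau(H_0)I
\]
lies in $\LL_2$. It is nonzero because $P$ is not a product. Choose $F\in W$ such that $E=\tau_2(H(I\otimes F))$ is nonzero.

Let $H_{0i}$ be a copy of $H$ on wires $0$ and $i$. Consider $X=\tau_0(e^{t_1H_{01}}\cdots e^{t_nH_{0n}})$. For nonempty $S\subseteq[n]$, the coefficient of $\prod_{i\in S}t_i$ in $X$ is an operator $M_S\in W_\C^{\otimes S}$ on the wires in $S$. Its pairing with $F^{\otimes S}$ is $\tau(E^{|S|})$. The coefficient of $t_1\cdots t_n$ in $\log X$ is
\[
\sum_\pi(-1)^{|\pi|-1}(|\pi|-1)!\bigotimes_{S\in\pi}M_S\ \in\ \operatorname{Lie}(K_n)\cap W_\C^{\otimes n},
\]
where $\pi$ runs over the set partitions of $[n]$. By the moment--cumulant formula, its pairing with $F^{\otimes n}$ is the $n$th derivative of $\log\tau(e^{zE})$ at $0$. This function is $O(|z|)$ on the real line and has second derivative $\tau(E^2)>0$ at $0$. So it is not a polynomial, and infinitely many of these derivatives are nonzero.
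\end{proof}

We now view elements of $\LL_4$ as operators on $W\otimes W$.

\begin{lemma}\label{lem:projector}
There is an algebraic $\Pi\in\LL_4$ with the following property. Let $e_1,\dots,e_n$ be the edges of a connected loopless graph on $m\ge2$ vertices. Let $\Pi_e$ act on the two factors of $W^{\otimes m}$ indexed by the ends of $e$. Then $\tr(\Pi_{e_n}\cdots\Pi_{e_1})>0$.
\end{lemma}

\begin{proof}
Let $T_1,\dots,T_s$ be an algebraic basis of $\LL_4$, and let $\Pi$ be the orthogonal projector onto the sum of their ranges. It is a polynomial without constant term in $\sum_iT_iT_i^{\mathrm T}$, so it lies in $\LL_4$ by Lemma~\ref{lem:lie}.

Let $T\in\LL_j$ with $j\ge3$, and view $T$ as a matrix whose rows are indexed by any two of its legs. Then $TT^{\mathrm T}$ is a connected network, so it lies in $\LL_4$. It has the same range as $T$. Thus applying $\Pi$ to any two legs of $T$ leaves $T$ unchanged.

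The product $M=\Pi_{e_n}\cdots\Pi_{e_1}$ is a connected network, so $M\in\LL_{2m}$. Hence $\Pi_eM=M$ for every $e$, and $M^2=M$. By Lemma~\ref{lem:lie} there is a nonzero $T\in\LL_j$ with $j>m$. Applying $M$ to $m$ legs of $T$ leaves $T$ unchanged, so $M\ne0$. Therefore $\tr M=\rank M>0$.
\end{proof}

We also regard $\Pi$ as a multilinear form in four vectors of $W_\C$.

\begin{lemma}\label{lem:moments}
Let $\xi_1,\xi_2,\dots$ be independent standard Gaussian vectors in $W$, and let
\[
p=\sum_{j=1}^sc_j\,\Pi(\xi_{b(j,1)},\xi_{b(j,2)},\xi_{b(j,3)},\xi_{b(j,4)}),\qquad c_j\in\{\pm1,\pm i\},
\]
where the four indices in each term are distinct. Given this expression and $n$ in unary, $\E[p^n]$ can be computed in polynomial time with an oracle for $\Holant(\F)$.
\end{lemma}

\begin{proof}
For each index $b$ that occurs, take a bundle of $N$ wires. For $j=1,\dots,s$, and then for $(a_1,\dots,a_4)\in[N]^4$ in lexicographic order, apply the four-wire operator $e^{tc_j\Pi}$ to wires $a_1,\dots,a_4$ of the bundles $b(j,1),\dots,b(j,4)$. Here the exponential is taken in $\operatorname{End}(V^{\otimes4})$. Let $z(N)$ be the coefficient of $t^n$ in the normalized trace of the product. Only four different operators occur, and they lie in $K_4$ for every $t$. So $z(N)$ can be computed in time polynomial in $N$, $s$ and $n$, by substituting truncated power series into the polynomial of Lemma~\ref{lem:words}.

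Each term of $z(N)$ is the trace of a product of $n$ copies of $\Pi$, times a coefficient. It vanishes if some wire is touched exactly once, because elements of $W$ are traceless. So at most $2n$ wires are touched. The term depends only on the relative order of the touched wires within each bundle, and not on their positions. Hence $z(N)$ is a polynomial in $N$ of degree at most $2n$, which we find by interpolation.

Only terms that touch exactly $2n$ wires, each twice, contribute to the coefficient of $N^{2n}$. In these terms the order of the factors is irrelevant, since $\tau(EF)=\tau(FE)$. The coefficient is therefore $1/n!$ times a sum over sequences $(j_1,\dots,j_n)$ and over pairings of the $4n$ legs within bundles. The summand is $c_{j_1}\cdots c_{j_n}$ times the contraction along the pairing. By Wick's formula this coefficient is $\E[p^n]/n!$.
\end{proof}

\begin{theorem}\label{thm:product}
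Let $\F$ be self-adjoint. If $\cl\F$ contains a positive definite operator on $V\otimes V$ that is not a tensor product, then $\Holant(\F)$ is hard.
\end{theorem}

\begin{proof}
We reduce from (IS). Let $G$ be a connected loopless $3$-regular graph with edges $e_1,\dots,e_n$. At each vertex, list the three incident edges in this order. Introduce three \emph{arcs}, leading from each of these edges to the next one cyclically. There are $2n$ arcs in all. For each arc $a$ and bit $x$, take a complex Gaussian vector $\zeta_{a,x}=\xi_{a,x}+i\xi'_{a,x}$, with all the real vectors independent and standard.

For an edge $e=uv$, let $a,b$ be the arcs leaving $e$ at $u,v$, and let $a',b'$ be the arcs entering it there. Put
\[
p_e=\sum_{(x,y)\in\{0,1\}^2\setminus\{(1,1)\}}\Pi(\zeta_{a,x},\zeta_{b,y},\bar\zeta_{a',x},\bar\zeta_{b',y}),\qquad p=\sum_ep_e .
\]
After expansion, $p$ has the form required in Lemma~\ref{lem:moments}.

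Multiplying both vectors of one arc by a common phase preserves the distribution. So $\E\prod_ep_e^{m_e}$ vanishes unless $m_e$ takes the same value at the two ends of every arc. As $G$ is connected, all the $m_e$ must then be equal. Hence $\E[p^n]=n!\,\E\prod_ep_e$.

In this last expectation each arc forces its two bits to agree, and contracts its two $W$-legs with a factor $2$. The surviving choices of bits are the independent sets of $G$. If there are $i(G)$ of them, then
\[
\E[p^n]=n!\;2^{2n}\,\tr(\Pi_{e_n}\cdots\Pi_{e_1})\;i(G).
\]
Keeping only the term $(x,y)=(0,0)$ in each $p_e$ gives the same expression without the factor $i(G)$. This second value is nonzero by Lemma~\ref{lem:projector}, and the quotient is $i(G)$.
\end{proof}

\section{Complex Signatures}\label{sec:complex}

We begin with the tractable cases.

\begin{lemma}\label{lem:easy}
The problems asserted to be in {\rm FP} in Theorems~\ref{thm:main} and~\ref{thm:pair} are in {\rm FP}.
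\end{lemma}

\begin{proof}
We may assume that the input graph is connected. Its value is a sum over the direct summands of the matrix and, for a bipartite summand, over at most two choices of sides. Each term has the form
\[
\lambda^{|E|}\sum_\sigma\prod_vQ_v(\sigma(v))\prod_{uv}\chi(\sigma(u),\sigma(v)),
\]
where $Q_v$ is one of the quadratic functions $\theta^k$ and $\eta^\ell$. Let $Q$ be quadratic, put $\beta(x,y)=Q(x+y)/(Q(x)Q(y))$, and let $e_1,e_2,\dots$ generate the group. Then
\[
Q\Bigl(\sum_in_ie_i\Bigr)=\prod_iQ(e_i)^{n_i}\beta(e_i,e_i)^{n_i(n_i-1)/2}\prod_{i<j}\beta(e_i,e_j)^{n_in_j}.
\]
It follows that the values of $Q$ are roots of unity. For a fixed and sufficiently divisible $N$, the summand above is therefore $e^{2\pi ip/N}$, where $p$ is an integer polynomial of degree at most two in the coordinates of the $\sigma(v)$. Letting every coordinate range over $\mathbb Z_N$ counts all assignments equally often. Now apply (GS).
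\end{proof}

\subsection{Diagonalization}

The next theorem is the main step. Its last assertion concerns an actual gate, which is what allows us to use it in reductions.

\begin{theorem}\label{thm:diagonal}
Let $\F$ be self-adjoint, and suppose that $\Holant(\F)$ is not hard. Let $f\in\F$ be symmetric, with $k\ge3$ outputs, no inputs, and $\rho_f$ invertible. Then there is an algebraic orthonormal basis $u_1,\dots,u_r$ such that
\[
f=\sum_x\lambda_xu_x^{\otimes k},\qquad\lambda_x>0 .
\]
Moreover, some $\F$-gate has signature $\sum_x\mu_x(u_x^\dagger)^{\otimes k}$ with every $\mu_x\ne0$.
\end{theorem}

\begin{proof}
Let $\ZZ$ be the union of the irreducible components of $\cl\F\cap V^{\otimes k}$ that contain $f$. It is a cone, and it is invariant under permutations of the legs. Its adjoint $\ZZ^\dagger$ is the union of the components through $f^\dagger$. Multiples of gate signatures are Zariski dense in every component, and hence in both $\ZZ$ and $\ZZ^\dagger$. Also, every Euclidean neighborhood of $f$ in $\ZZ$ is Zariski dense in $\ZZ$, and so has the same linear span.

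Choose an orthogonal decomposition $V=U_1\oplus\dots\oplus U_s$ into as many nonzero subspaces as possible, subject to
\[
\ZZ\subseteq U_1^{\otimes k}\oplus\dots\oplus U_s^{\otimes k}.
\]
The span of $\ZZ$ has an algebraic basis, so we can take the $U_i$ to be algebraic. We will show that each $U_i$ is a line. This suffices. Indeed, $f$ is then diagonal with nonzero coefficients, which a choice of phases makes positive. The set $\ZZ^\dagger$ consists of diagonal tensors and contains $f^\dagger$. By density it contains a gate signature with no zero coefficient.

\medskip\noindent\emph{Restriction to one summand.}
Fix $U=U_i$ and an algebraic orthonormal basis of $U$. Let $\F_U$ consist of the restrictions to $U$ of the gate signatures in $\ZZ\cup\ZZ^\dagger$. By density, $\cl{\F_U}$ contains the restriction of every member of $\ZZ\cup\ZZ^\dagger$. So $\F_U$ is self-adjoint.

To evaluate a connected grid over $\F_U$, replace each vertex by its $\F$-gate and insert the projector onto $U$ on one edge. All these gates respect the decomposition, so the projector confines every edge of the original grid to $U$. By Lemma~\ref{lem:once}, $\Holant(\F_U)$ is not hard. From now on, $f$, $\rho=\rho_f$ and $\ZZ$ denote their restrictions to $U$.

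\medskip\noindent\emph{A ladder.}
For $h\in\ZZ$ near $f$, the matrix $R_h=\sum_ah_a\bar f_a$ is near $\rho$ and is invertible. Define
\[
\Phi_0(Y)=\sum_b\bar f_bYf_b,\qquad
\Phi_h(Y)=\sum_{a,b}(R_h^{-1}h_a\bar f_b)\,Y\,(R_h^{-1}h_a\bar f_b)^\dagger .
\]
The span of the Kraus operators of $\Phi_h$ contains $I$, as we see by summing those with $a=b$.

Choose a basis of the span of $\ZZ$ from members of $\ZZ$ close to $f$. List all $k!$ permutations of the legs of each basis element as $h_1,\dots,h_t$. The number $t$ does not depend on the choice. Put
\[
\Phi=\Phi_0\Phi_{h_1}\cdots\Phi_{h_t},\qquad\Theta=\Phi^*\Phi,
\]
where $*$ is the adjoint for the inner product $\tr(X^\dagger Y)$. If every $h_j$ is replaced by $f$, then $\Phi$ becomes $(\Phi_0\Lambda\Phi_0^*)^t\Phi_0$, where $\Lambda(Y)=\rho^{-1}Y\rho^{-1}$ is positive definite. This map has the same rank as $\Phi_0$. Rank is lower semicontinuous, so we can take the $h_j$ close enough to $f$ that, in the operator norm,
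\begin{equation}\label{eq:close}
\rank\Phi\ge\rank\Phi_0,\qquad 2\,\|R_{h_j}-\rho\|\,\|R_{h_j}^{-1}\|<1\quad(1\le j\le t).
\end{equation}

As a signature with four legs, $\Theta$ lies in $\cl{\F_U}$. It is a ladder in which each summation index joins $k-2$ legs of $f$ or $h_j$ to the corresponding legs of its adjoint. The matrices $R_{h_j}^{-1}$ and their adjoints lie in the group $K_1$ of $\F_U$.

\medskip\noindent\emph{The Kraus operators of $\Theta$ have no common invariant subspace except $0$ and $U$.}
Their span is closed under adjoints. It contains all $f_a\bar f_b$, and hence $\rho$. It also contains all $\rho R_h^{-1}h_a\bar f_b$ for $h\in\{h_1,\dots,h_t\}$. Let $P$ be the orthogonal projector onto a common invariant subspace. Then $P$ commutes with $f_a\bar f_b$, with $\rho$, and with $R_h^{-1}h_a\bar f_b$.

We first move $P$ between the legs of $f$, as in Harrison's theory of the center of a form \cite{Harrison}. Since $P$ commutes with $f_a\bar f_b$, the spaces $\sum_b\bar f_b(\operatorname{im}P)$ and $\sum_b\bar f_b(\ker P)$ are orthogonal. Let $\tilde P$ be the orthogonal projector onto the first. Then $\tilde P\bar f_b=\bar f_bP$. Taking adjoints gives $Pf_b=f_b\tilde P$, that is, $P^{(1)}f=(\tilde P^{\mathrm T})^{(2)}f$. The right side is unchanged when legs $1$ and $3$ are exchanged, so $P^{(1)}f=P^{(3)}f$. By symmetry $P^{(1)}f=P^{(2)}f$. Equivalently,
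\[
\bar f_bP=P^{\mathrm T}\bar f_b\quad\text{for all }b .
\]

Now let $h=h_j$ and $Q=R_hPR_h^{-1}$. Since $P$ commutes with $R_h^{-1}h_a\bar f_b$, we have $Qh_a\bar f_b=h_aP^{\mathrm T}\bar f_b$. The columns of the matrices $\bar f_b$ span the whole space, so $Q^{(1)}h=P^{(2)}h$. The same argument for a permuted copy of $h$ gives a matrix $Q'$ with $Q'^{(3)}h=P^{(1)}h$. Operators on different legs commute, and therefore
\[
(PQ)^{(1)}h=P^{(1)}P^{(2)}h=Q'^{(3)}P^{(2)}h=Q'^{(3)}Q^{(1)}h=(QP)^{(1)}h .
\]
Thus $(PQ-QP)R_h=0$, and the idempotents $P$ and $Q$ commute. It follows that $(Q-P)^3=Q-P$. On the other hand, $Q-P=[R_h-\rho,P]R_h^{-1}$ has norm less than $1$ by \eqref{eq:close}. Hence $Q=P$.

We have shown that $P^{(1)}h=P^{(2)}h$ for every $h_j$, and so for every $h\in\ZZ$. By permutation invariance the same holds for every pair of legs. Thus $\ZZ\subseteq(\operatorname{im}P)^{\otimes k}\oplus(\ker P)^{\otimes k}$. Our decomposition has the largest possible number of summands, so $P=0$ or $P=I$.

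\medskip\noindent\emph{The dimension of $U$.}
The map $\Theta$ is positive semidefinite and preserves Hermitian matrices. It therefore has an orthonormal basis of Hermitian eigenvectors $X_j$, with eigenvalues $\alpha_j\ge0$. By (PF) we can take $X_1$ positive definite and $\alpha_1>\alpha_j$ for $j>1$. Regrouping the four legs of $\Theta^n$ gives the two-wire operator
\[
\sum_j\alpha_j^n\,X_j\otimes X_j\ \in\ \cl{\F_U}.
\]
For large $n$ it is positive definite, so by Theorem~\ref{thm:product} it is a tensor product. Hence $\alpha_j=0$ for $j>1$. Then $\Phi$ has rank one, and so does $\Phi_0$ by \eqref{eq:close}.

This means that the matrix with entries $\sum_bf(x,y,b)\overline{f(x',y',b)}$, with rows $(x,y)$ and columns $(x',y')$, is a tensor product. Both of its partial traces equal $\rho$, so it is invertible. But it annihilates every antisymmetric vector in $U\otimes U$. Hence $\dim U=1$.
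\end{proof}

\subsection{Gauss blocks}

In this subsection $(f,g)$ is a balanced pair with $k,\ell\ge3$, and $\Holant(f,g)$ is not hard. By Lemma~\ref{lem:adjoint}, Theorem~\ref{thm:diagonal} applies to $f$. With inputs and outputs exchanged it also applies to $g$. We obtain orthonormal bases with
\[
f=\sum_x\lambda_xu_x^{\otimes k},\qquad g=\sum_y\kappa_y(v_y^\dagger)^{\otimes\ell},\qquad\lambda_x,\kappa_y>0 .
\]
Define a unitary matrix $S$ and a matrix $B$ by
\begin{equation}\label{eq:B}
S_{xy}=v_y^\dagger u_x,\qquad B(x,y)=\lambda_x^{1/k}\kappa_y^{1/\ell}S_{xy}.
\end{equation}
Every grid has value $\sum_\sigma\prod_{uv}B(\sigma(u),\sigma(v))$. The vectors $u_x$ and $v_y$ are eigenvectors of $\rho=\rho_f=\rho_g$, with eigenvalues $\lambda_x^2$ and $\kappa_y^2$. Hence
\begin{equation}\label{eq:weights}
S_{xy}\ne0\quad\Longrightarrow\quad\lambda_x=\kappa_y .
\end{equation}

A \emph{signed graph} is a bipartite multigraph with positive and negative edges. Its vertices take values in $[r]$. An edge with left value $x$ and right value $y$ has weight $S_{xy}$ if positive and $\bar S_{xy}$ if negative. The value of the graph is the sum over assignments of the product of the weights. The \emph{charge} of a vertex is its number of positive edges minus its number of negative edges. A vertex is \emph{admissible} if its charge is divisible by $k$ (on the left) or by $\ell$ (on the right).

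\begin{lemma}\label{lem:signed}
Evaluating signed graphs with all vertices admissible reduces to $\Holant(f,g)$.
\end{lemma}

\begin{proof}
Contracting $f$ with the gate of Theorem~\ref{thm:diagonal} along $k-1$ legs gives $D=\sum_x\lambda_x\mu_xu_xu_x^\dagger\in K_1$. Also $\rho^{\pm1/2}\in K_1$ by \eqref{eq:powers}. By Lemma~\ref{lem:words} we may attach $\rho^{-1/2}$ to one leg of $f$, and $\rho^{1/2}D^{-1}$ to one leg of the gate. This gives the two signatures $\sum_xu_x^{\otimes k}$ and $\sum_x(u_x^\dagger)^{\otimes k}$.

A connected gate built from these two has signature $\sum_xu_x^{\otimes a}\otimes(u_x^\dagger)^{\otimes b}$. Every pair $(a,b)$ with $k\mid a-b$ can be obtained. Start with a long path that alternates between the two signatures and uses each equally often. Since $k\ge3$, it has many free legs of both kinds. Attach $|a-b|/k$ further copies of the appropriate signature, and then join the surplus outputs to the surplus inputs.

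These gates realize the admissible left vertices. The same construction with $g$ realizes the right vertices. Joining them gives the weights $v_y^\dagger u_x=S_{xy}$ and $u_x^\dagger v_y=\bar S_{xy}$.
\end{proof}

Degrees are now unbounded, and the rest of the argument follows a known pattern. The next lemma is a form of the block orthogonality condition of \cite{CC}, and the group structure after it parallels \cite{GGJT,CCL}.

\begin{lemma}\label{lem:orth}
Take a signed graph with one distinguished vertex and a list of further distinguished vertices. Suppose that all other vertices are admissible. Let $H_z(x)$ be its value when the first vertex is fixed to $x$ and the list is fixed to $z$. Then any two of the vectors $H_z\in\C^r$ are linearly dependent or orthogonal.
\end{lemma}

\begin{proof}
The symmetric nonnegative matrix $N(z,z')=|\sum_xH_z(x)\overline{H_{z'}(x)}|^2$ is realized by gluing four copies of the graph, two of them with all signs reversed. Every glued vertex has charge zero. So $Z_N$ on arbitrary graphs reduces to $\Holant(f,g)$ by Lemma~\ref{lem:signed}, and is not hard.

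If $N(z,z')>0$, then $N(z,z)>0$. The component of $N$ containing $z$ and $z'$ is then not bipartite, and has rank one by (BG). Thus $N(z,z')^2=N(z,z)N(z',z')$. This is equality in the Cauchy--Schwarz inequality.
\end{proof}

\begin{theorem}\label{thm:gauss}
After permuting its rows and columns, $B$ is a direct sum of $(k,\ell)$-Gauss blocks.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:orth} to $H_y(x)=S_{xy}\bar S_{xy}$. Any two columns of the doubly stochastic matrix $(|S_{xy}|^2)$ are then equal or have disjoint supports. So $S$ is a direct sum of square blocks $L\times R$, on each of which $|S_{xy}|$ is a positive constant. By \eqref{eq:weights}, $B$ is a scalar multiple of $S$ on each block.

Fix a block, and choose any base points $0\in L$ and $0\in R$. Put
\begin{equation}\label{eq:dephase}
\theta(x)=\frac{S_{x0}}{S_{00}},\qquad\eta(y)=\frac{S_{0y}}{S_{00}},\qquad\chi(x,y)=\frac{S_{xy}S_{00}}{S_{x0}S_{0y}} .
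\end{equation}
These numbers have modulus one, and $S_{xy}=S_{00}\theta(x)\eta(y)\chi(x,y)$. The columns $\chi_y=\chi(\cdot,y)$ form an orthogonal basis of $\C^L$.

Next apply Lemma~\ref{lem:orth} to $H_{y,y'}(x)=S_{xy}\bar S_{xy'}$. For $y,y'\in R$ this vector is proportional to the pointwise product $\chi_y\bar\chi_{y'}$, and taking $y'=0$ gives the basis vectors. So $\chi_y\bar\chi_{y'}$ is proportional to some $\chi_{y''}$. The two are equal, since both take the value $1$ at $0$. The columns therefore form an abelian group under pointwise multiplication, and we transfer this structure to $R$. The rows of $\chi$ are $|R|$ distinct characters of $R$, so they form its dual group. We transfer that structure to $L$. Now $\chi$ is a perfect pairing.

It remains to show that $Q=\theta^k$ is quadratic; the proof for $\eta^\ell$ is the same with the sides exchanged. Consider
\[
H_{z,z',y_1,\dots,y_k}(x)=\sum_{x'}\Bigl|\sum_yS_{xy}S_{zy}\bar S_{z'y}\bar S_{x'y}\Bigr|^2\prod_{i=1}^kS_{x'y_i}.
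\]
The vertex $x'$ has charge $k$ and the two copies of $y$ have charge zero, so Lemma~\ref{lem:orth} applies. Take $z\in L$, $z'=0$, $y_1\in R$ and $y_2=\dots=y_k=0$. The squared modulus is a positive constant when $x\in L$ and $x'=x+z$, and is zero otherwise. So the vector is supported on $L$, where it is proportional to $Q(x+z)\chi(x,y_1)$.

The vectors with $z=0$ form an orthogonal basis of $\C^L$. Hence for each $z$ there is a $y$ such that $Q(x+z)$ is proportional to $Q(x)\chi(x,y)$. Setting $x=0$ shows that the constant is $Q(z)$. Thus $Q(x+z)/(Q(x)Q(z))$ is a character in $x$, and by symmetry also in $z$.
\end{proof}

\subsection{The classification}

\begin{proof}[Proof of Theorem~\ref{thm:pair}]
Lemma~\ref{lem:easy} gives the algorithm. By Lemma~\ref{lem:balance} we may assume that the pair is balanced. If the problem is not hard, then Theorem~\ref{thm:gauss} provides the matrix $B$. If it is hard, then Corollary~\ref{cor:girth} gives hardness on simple graphs of girth at least $\gamma$.
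\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemma~\ref{lem:easy} again gives the algorithm. Take $f$ from part 2 of Lemma~\ref{lem:balance}, and let $g$ be the same array with its legs read as inputs. If $\Holant(f,g)$ is hard, then Corollary~\ref{cor:girth} gives the stated hardness. Suppose that it is not hard. We show that case 1 or case 2 holds.

Reversing all edges of a gate exchanges the roles of $f$ and $g$. So in \eqref{eq:B} we may take $v_y=\bar u_y$ and $\kappa_y=\lambda_y$. With $c_x=\lambda_x^{1/k}u_x$ we have $f=\sum_xc_x^{\otimes k}$ and $B(x,y)=c_x^{\mathrm T}c_y$. Hence $B$ is symmetric, and $Z_A=Z_B$ on all $k$-regular graphs, bipartite or not.

Transposition permutes the blocks $L\times R$ of $B$, so $L$ and $R$ are equal or disjoint. If they are disjoint, the block and its transpose form a summand of the second kind in the definition of a $k$-Gauss matrix. If $L=R$, use the same base point on both sides in \eqref{eq:dephase}. Then $\theta=\eta$, the pairing $\chi$ is symmetric, and the two group structures agree. Thus $B$ is a $k$-Gauss matrix of order at most $\rank A$. If $A$ is singular, this is case 2.

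Suppose that $A$ is nonsingular. The vectors $b_x$ in the proof of Lemma~\ref{lem:balance} form a basis of $\C^q$, so the form $\sum_x(b_x^{\mathrm T}\xi)^k$ has nonzero discriminant. The modulus of the discriminant is constant on the closure of an orthogonal orbit. A form that depends on fewer than $q$ variables has discriminant zero. Hence no dimension was lost in Lemma~\ref{lem:balance}, and the $c_x$ form a basis of $\C^q$.

The Hessian determinant of $\sum_x(c_x^{\mathrm T}\xi)^k$ is a nonzero multiple of $\prod_x(c_x^{\mathrm T}\xi)^{k-2}$. So $f$ determines such a basis up to order and multiplication by $k$th roots of unity. In particular $f$ has finite stabilizer, and its orthogonal orbit has the largest possible dimension. The boundary of an orbit consists of orbits of smaller dimension. Therefore $f$ lies in the orbit of $f_A$ itself. By the uniqueness just noted, after relabeling we have $A(x,y)=\omega_x\omega_yB(x,y)$ with $\omega_x^k=1$. These roots of unity can be absorbed into $\theta$ and $\eta$, so $A$ is a $k$-Gauss matrix.
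\end{proof}

\section{Nonnegative Signatures}\label{sec:nonneg}

To apply Theorem~\ref{thm:main} to a nonnegative matrix, we compare the spectra of transfer matrices. Let $A$ be any symmetric matrix, and let $A'$ be its entrywise $(k-1)$st power. A \emph{chain} is a path that alternates between single edges and $(k-1)$-fold edges, beginning and ending with a single edge. With $n$ multiple edges its matrix is $J_n=(AA')^nA$, which is symmetric.

Fix $m\ge2$. A \emph{layer} has vertices $u_i,v_i$ for $i\in\mathbb Z_m$, an edge $u_iv_i$ for each $i$, and $k-2$ such chains from each $v_i$ to $u_{i+1}$. Arrange $j$ layers in a ring, joining each $v_i$ to the vertex $u_i$ of the next layer. The resulting graph is $k$-regular, and its partition function is $\tr T_{A,n}^j$, where
\[
T_{A,n}(x,x')=\sum_y\prod_{i\in\mathbb Z_m}A(x_i,y_i)\,J_n(x_{i+1},y_i)^{k-2}\,A(y_i,x'_i).
\]

\begin{lemma}\label{lem:flat}
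If $C$ is a $k$-Gauss matrix of order at most $q$, then the nonzero eigenvalues of $T_{C,n}$ have at most $q$ distinct moduli.
\end{lemma}

\begin{proof}
The index set of $C$ is partitioned into at most $q$ groups, with two groups for each bipartite summand. The vertices $u_i$ of two consecutive layers are joined to one another by walks of even length. So, apart from zero rows and columns, $T_{C,n}$ is a direct sum of matrices $T$ indexed by $L^m$, one for each group $L$. We show that the nonzero eigenvalues of each $T$ have the same modulus.

The values of $\theta$, $\eta$ and $\chi$ generate a finite group $\Omega$ of roots of unity. Fix $j$. Up to a common power of $\lambda$, each entry of $T^j$ is an element of $\Omega$ times a sum
\[
s(\psi)=\sum_wQ(w)\psi(w)
\]
over the assignments $w$ to the internal vertices. These assignments form a finite abelian group. The function $Q$ is quadratic, because internal vertices have degree $k$, and it is the same for all entries. The character $\psi$ depends on the entry. Both take values in $\Omega$.

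Let $\beta(w,w')=Q(w+w')/(Q(w)Q(w'))$. Translating the sum by an element of the radical of $\beta$ shows that $s(\psi)=0$ unless $Q\psi=1$ on the radical. If $s(\psi)$ and $s(\psi')$ are both nonzero, then $\psi$ and $\psi'$ agree on the radical, so $\psi'=\psi\,\beta(\cdot,a)$ for some $a$. Translating by $a$ gives $s(\psi)=Q(a)\psi(a)s(\psi')$.

Thus $T^j$ is a scalar multiple of a matrix with entries in $\Omega\cup\{0\}$. There are finitely many such matrices. So either $T$ is nilpotent, or $T^j=cT^{j'}$ for some $j\ne j'$ and $c\ne0$. In both cases the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonneg}]
The algorithm is part of (BG). Suppose that some connected component of $A$ fails the condition. If it is bipartite, let $L$ and $R$ be its two sides. Otherwise let $L=R$ be the whole component. The submatrix $B=A[L,R]$ has rank at least two and no zero column, and $BB^{\mathrm T}$ is primitive. Take $m=q$.

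Let $B'=A'[L,R]$. Then $J_n[L,R]=(BB'^{\mathrm T})^nB$, and $BB'^{\mathrm T}$ is primitive. By the classical Perron--Frobenius theorem, suitable scalar multiples of $J_n[L,R]$ converge to $ab^{\mathrm T}$ for positive vectors $a$ and $b$. The submatrix of $T_{A,n}$ indexed by $L^q$ is a direct summand of $T_{A,n}$. After scaling, it converges to
\[
(DBD'B^{\mathrm T})^{\otimes q},\qquad D=\operatorname{diag}(a)^{k-2},\quad D'=\operatorname{diag}(b)^{k-2}.
\]
The matrix $DBD'B^{\mathrm T}$ is primitive, and it is similar to a positive semidefinite matrix of rank at least two. So it has two distinct positive eigenvalues, and its $q$th tensor power has at least $q+1$. For large $n$, the nonzero eigenvalues of $T_{A,n}$ therefore have at least $q+1$ distinct moduli.

Suppose that $Z_A=Z_C$ on $k$-regular graphs for a $k$-Gauss matrix $C$ of order at most $q$. Then $\tr T_{A,n}^j=\tr T_{C,n}^j$ for all $j\ge1$, so the two transfer matrices have the same nonzero eigenvalues. This contradicts Lemma~\ref{lem:flat}. Hence neither tractable case of Theorem~\ref{thm:main} holds, and that theorem gives the stated hardness.
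\end{proof}

\begin{thebibliography}{99}\small

\bibitem{BG} A.~Bulatov and M.~Grohe. The complexity of partition functions. \emph{Theoret. Comput. Sci.} 348 (2005), 148--186.

\bibitem{CC} J.-Y.~Cai and X.~Chen. Complexity of counting CSP with complex weights. \emph{J. ACM} 64 (2017), article 19.

\bibitem{CCLL} J.-Y.~Cai, X.~Chen, R.~Lipton and P.~Lu. On tractable exponential sums. In \emph{Frontiers in Algorithmics}, 2010, 148--159.

\bibitem{CCL} J.-Y.~Cai, X.~Chen and P.~Lu. Graph homomorphisms with complex values: a dichotomy theorem. \emph{SIAM J. Comput.} 42 (2013), 924--1029.

\bibitem{CFL} J.-Y.~Cai, A.~Z.~Fan and Y.~Liu. Bipartite 3-regular counting problems with mixed signs. arXiv:2110.01173.

\bibitem{CG} J.-Y.~Cai and A.~Govorov. Dichotomy for graph homomorphisms with complex values on bounded degree graphs. arXiv:2004.06620.

\bibitem{CGW1} J.-Y.~Cai, H.~Guo and T.~Williams. A complete dichotomy rises from the capture of vanishing signatures. \emph{SIAM J. Comput.} 45 (2016), 1671--1728.

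\bibitem{CGW2} J.-Y.~Cai, H.~Guo and T.~Williams. The complexity of counting edge colorings and a dichotomy for some higher domain Holant problems. arXiv:1404.4020.

\bibitem{CK} J.-Y.~Cai and M.~Kowalczyk. Spin systems on $k$-regular graphs with complex edge functions. \emph{Theoret. Comput. Sci.} 461 (2012), 2--16.

\bibitem{CKW} J.-Y.~Cai, M.~Kowalczyk and T.~Williams. Gadgets and anti-gadgets leading to a complexity dichotomy. arXiv:1108.3383.

\bibitem{CT} J.-Y.~Cai and Z.~Tang. Entrywise logarithmic matrix algebra and dichotomy of planar graph homomorphisms. arXiv:2610.00828.

\bibitem{CY} J.-Y.~Cai and B.~Young. Vanishing signatures, orbit closure, and the converse of the Holant theorem. arXiv:2509.10991.

\bibitem{DR} J.~Draisma and G.~Regts. Tensor invariants for certain subgroups of the orthogonal group. \emph{J. Algebraic Combin.} 38 (2013), 393--405.

\bibitem{DG} M.~Dyer and C.~Greenhill. The complexity of counting graph homomorphisms. \emph{Random Structures Algorithms} 17 (2000), 260--289.

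\bibitem{EH} D.~E.~Evans and R.~H{\o}egh-Krohn. Spectral properties of positive maps on $C^*$-algebras. \emph{J. London Math. Soc.} (2) 17 (1978), 345--355.

\bibitem{GGJT} L.~A.~Goldberg, M.~Grohe, M.~Jerrum and M.~Thurley. A complexity dichotomy for partition functions with mixed signs. \emph{SIAM J. Comput.} 39 (2010), 3336--3402.

\bibitem{GCD} A.~Govorov, J.-Y.~Cai and M.~Dyer. A dichotomy for bounded degree graph homomorphisms with nonnegative weights. \emph{J. Comput. System Sci.} 132 (2023), 1--15.

\bibitem{Harrison} D.~K.~Harrison. A Grothendieck ring of higher degree forms. \emph{J. Algebra} 35 (1975), 123--138.

\bibitem{KN} G.~Kempf and L.~Ness. The length of vectors in representation spaces. In \emph{Algebraic Geometry}, Lecture Notes in Math. 732, 1979, 233--243.

\bibitem{KC} M.~Kowalczyk and J.-Y.~Cai. Holant problems for regular graphs with complex edge functions. In \emph{STACS}, 2010. arXiv:1001.0464.

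\bibitem{LM1} C.~Liu and B.~Meng. A dichotomy for planar graph homomorphisms with nonnegative weights. arXiv:2610.05412.

\bibitem{LM2} C.~Liu and B.~Meng. A Holant$^*$ dichotomy for a single real symmetric ternary signature on arbitrary finite domains. arXiv:2612.34529.

\bibitem{LMW} C.~Liu, B.~Meng and J.~Wang. A full complexity dichotomy for complex-valued Boolean Holant problems. arXiv:2610.00081.

\bibitem{YL} Y.~Liu. A dichotomy for cubic bipartite Holant problems with complex algebraic weights. arXiv:2609.33473.

\bibitem{RE} \emph{Reflected entropy and the Holant dichotomy}. Preprint, arXiv:2612.48959.

\bibitem{XZZ} M.~Xia, P.~Zhang and W.~Zhao. Computational complexity of counting problems on 3-regular planar graphs. \emph{Theoret. Comput. Sci.} 384 (2007), 111--125.

\bibitem{Zhou} Y.~Zhou. A dichotomy for complex-valued Holant problems on every finite domain. arXiv:2612.25884.

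\end{thebibliography}

\end{document}
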